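\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
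\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}

\title[The $(2,1)$ Schoen--Wolfson cone]{Minimality of the $(2,1)$ Schoen--Wolfson cone \\ and of the double-covering map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D12, Secondary: 49Q05, 74B20}
\keywords{Lagrangian Plateau problem, Schoen--Wolfson cones, complex phase, incompressible elasticity}

\begin{document}
\maketitle

Schoen and Wolfson found a family of Lagrangian cones in $\C^2$ which model the singularities of area-minimizing Lagrangian surfaces. They showed that at least one of these cones is itself area-minimizing, and conjectured that the $(2,1)$ cone is the one. We prove that the $(2,1)$ cone has least area among all Lagrangian discs with the same boundary. One step, which resembles an estimate of Kunikawa--Takahashi \cite{KT20}, can be read as comparing the energy density of the {\it complex phase} with a first eigenvalue. As a consequence we settle the double-covering conjecture of incompressible elasticity: the map $re^{i\phi}\mapsto re^{2i\phi}/\sqrt2$ is the unique minimizer of the Dirichlet energy among area-preserving maps of the disc with its boundary values.

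\section{Introduction}
Let $\omega=dx_1\wedge dy_1+dx_2\wedge dy_2$ be the standard symplectic form of $\C^2$, and let $D\subset\C$ be the open unit disc. For coprime integers $p>q\geq1$, consider the closed curve
\[
\g_{p,q}(z):=\frac{1}{\sqrt{p+q}}\big(\sqrt q\,z^p,\ i\sqrt p\,\bar z^{\,q}\big),\qquad z\in\S^1=\p D.
\]
The cone over it is the {\it Schoen--Wolfson cone}
\[
C_{p,q}(re^{i\phi}):=r^{\sqrt{pq}}\,\g_{p,q}(e^{i\phi}),\qquad 0\leq r\leq1.
\]
This map is conformal and Lagrangian, and its area is $\pi\sqrt{pq}$.

Schoen--Wolfson \cite{SW01} minimized area among Lagrangian surfaces. They proved that a minimizer is a smooth branched immersion away from finitely many points, at which its tangent cones belong to this family. They also proved that $C_{p,q}$ is stable exactly when $p-q=1$, and that at least one of the stable cones minimizes area among Lagrangian discs. Such singularities do occur for minimizers in K3 surfaces \cite{Wol05}. These arguments are indirect and do not identify any minimizing cone. The conjecture of Schoen and Wolfson, as recorded in \cite[Sections 1 and 5]{LW09}, is that $C_{2,1}$ is area-minimizing and that no other cone in the family is.

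\subsection{Main result}
For $X\in W^{1,2}(D,\C^2)$ we write
\[
\s_X:=|\p_xX\wedge\p_yX|,\qquad \Area(X):=\int_D\s_X,\qquad E(X):=\frac12\int_D|\na X|^2.
\]
We call $X$ a {\it Lagrangian disc} if $X^*\omega=0$ almost everywhere. We say that $X$ {\it spans} $\g_{p,q}$ if its trace is $\g_{p,q}\circ v$ for some continuous map $v\colon\S^1\to\S^1$ of degree one. No further regularity is required of $X$, and $v$ need not be monotone.

\begin{thm}[Minimality of the $(2,1)$ cone]\label{main}
Every Lagrangian disc $X$ spanning $\g_{2,1}$ satisfies
\[
\Area(X)\geq\Area(C_{2,1})=\sqrt2\,\pi.
\]
If equality holds, then $X(z)\in C_{2,1}(\bar D)$ for almost every $z$ with $\s_X(z)>0$. If moreover $X$ is weakly conformal, then $X=C_{2,1}\circ m$ for a M\"obius transformation $m$ of $D$.
\end{thm}

Up to a dilation, $C_{2,1}$ is the graph of an area-preserving map of the plane. For an integer $n\geq2$, set
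\[
u_n(re^{i\phi}):=\frac{r}{\sqrt n}\,e^{in\phi},
\]
\[
\cA_n:=\big\{u\in W^{1,2}(D,\C)\ \big|\ \det\na u=1\text{ a.e.},\ u=u_n\text{ on }\p D\big\}.
\]
The {\it double-covering map} $u_2$ goes back to Ball \cite{Bal77}. The conjecture that it minimizes the Dirichlet energy in $\cA_2$ is stated and studied by Bevan \cite{Bev14}. Theorem \ref{main} implies this conjecture, together with uniqueness.

\begin{thm}[The double-covering conjecture]\label{dc}
Every $u\in\cA_2$ satisfies
\[
\int_D|\na u|^2\geq\int_D|\na u_2|^2=\frac{5\pi}{2},
\]
with equality only for $u=u_2$. More generally, if $h\colon[2,\infty)\to\R$ is convex and strictly increasing, then $u_2$ is the unique minimizer in $\cA_2$ of
\[
\int_Dh\big(\sqrt{2+|\na u|^2}\big).
\]
For $n\geq3$, the map $u_n$ does not minimize the Dirichlet energy in $\cA_n$.
\end{thm}

Theorem \ref{main} is the positive half of the conjecture of Schoen and Wolfson. We do not decide the other half, and we do not treat competitors of higher genus. We can show, however, that two natural kinds of competitor never improve on the remaining stable cones.

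\begin{thm}[The other stable cones]\label{other}
Let $p=q+1\geq2$, and let $X$ be a Lagrangian disc.
\begin{enumerate}
\item If the trace of $X$ is $\g_{p,q}$, then $E(X)\geq E(C_{p,q})$, with equality only for $X=C_{p,q}$.
\item Suppose that $X$ spans $\g_{p,q}$ and that $X(\rho z)=\diag(\rho^p,\rho^{-q})X(z)$, where $\rho=e^{2\pi i/\ell}$ for an integer $\ell\geq p$. Then $\Area(X)\geq\Area(C_{p,q})$.
\end{enumerate}
\end{thm}

Our energy identity (Proposition \ref{id}) resembles an estimate in \cite{KT20}. There a surface in a hyperk\"ahler manifold is studied through its complex phase $\Psi$, a map into the twistor sphere introduced in \cite{LW07}. The basic estimate of that paper closes because the first eigenvalue of the Laplacian dominates $|\na\Psi|^2$. The phase of a stable cone winds once around the equator, so it is not small. Nevertheless, if we transplant this phase to a competitor and rotate by half of its angle, then $\frac14|\na\Psi|^2$ appears as a potential, and it equals the first eigenvalue on each concentric circle (Remark \ref{phase}). This bounds the energy from below in terms of the boundary values.

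To pass from energy to area, we must allow every parametrization of the boundary, and then the bound has negative terms. For $C_{2,1}$ there are two. We remove one by choosing the position of the singular point of the phase. The other is then quadratically small, and is absorbed because $\sqrt2>4/3$ (Proposition \ref{bal}).

\subsection{Examples and relation to other results}
\subsubsection{Self-similar solutions}
Lee--Wang \cite{LW09} constructed shrinkers and expanders of the mean curvature flow which are asymptotic to the Schoen--Wolfson cones. For $q>1$ they obtained a Brakke flow resolving a single cone, and proposed this as evidence for the conjecture. As they point out, it gives no Lagrangian competitor with the same boundary. Their shrinker for $(p,q)=(2,1)$ is a M\"obius band, which Braxton--Lee--Zhu \cite{BLZ26} recently proved to be $F$-stable. That result concerns the Gaussian area of a smooth surface, and is independent of Theorem \ref{main}.

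\subsubsection{Wente's inequality}
The positivity behind Proposition \ref{id} is Wirtinger's inequality on concentric circles. The same mechanism gives the optimal constant in Wente's $L^\infty$ estimate \cite{Bar96,Top97}. Gaia--Orriols--Rivi\`ere \cite{GOR24} related optimal Wente constants to Schoen--Wolfson singularities, in a variational construction of Hamiltonian stationary surfaces. Proposition \ref{id} and Theorem \ref{other}~(1) should be seen as belonging to that circle of ideas. The main new step here is the control of all boundary parametrizations. It uses a normalization by M\"obius transformations in the manner of Hersch \cite{Her70}.

\subsubsection{Incompressible elasticity}
Bevan \cite{Bev14} showed that $u_2$ is stationary, with a logarithmic pressure. He proved that it minimizes among the maps in $\cA_2$ whose Fourier decomposition satisfies an additional condition. Dengler--Bevan \cite{DB24} constructed anisotropic energies for which covering maps are minimizers. For the Dirichlet energy, Bevan's expansion assigns the weight $k(k-\frac32)$ to the $k$-th Fourier mode, and this is negative for $k=1$. We also use a Fourier expansion, but in a conformal parametrization of the graph, where the weight becomes $k(k-1)$. The last assertion of Theorem \ref{dc} follows from a second variation computation of the type made in \cite{SW01}. We include it to show that $n=2$ is sharp.

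\subsection{Organization of the paper}
Section 2 collects the facts on Lagrangian discs and their parametrizations that we need. In Section 3 we prove the energy identity, then estimate its boundary term, and finally deduce the three theorems.

\section{Lagrangian discs}
We use the coordinates $z=e^{t+i\phi}$, with $t\leq0$, on the punctured disc. A prime denotes $d/dt$, and $\langle\cdot,\cdot\rangle$ is the real inner product. For $X\in W^{1,2}(D,\C^2)$ we expand
\[
X=\sum_{k\in\Z}X_k(t)e^{ik\phi},\qquad X_k(t)\in\C^2.
\]
Each $X_k$ is locally absolutely continuous on $(-\infty,0]$, and the $X_k(0)$ are the Fourier coefficients of the trace. By conformal invariance and Parseval's identity,
\begin{equation}\label{par}
E(X)=\pi\sum_k\int_{-\infty}^0\big(|X_k'|^2+k^2|X_k|^2\big)\,dt.
\end{equation}

\begin{lem}\label{action}
For $X\in W^{1,2}(D,\C^2)$ and every $t\leq0$,
\[
\int_{\{|z|<e^t\}}X^*\omega=\pi\sum_kk\,|X_k(t)|^2,
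\]
and the series converges absolutely. In particular, the sum vanishes for every $t$ if $X$ is a Lagrangian disc.
\end{lem}
\begin{proof}
For smooth $X$, Stokes' theorem shows that both sides equal $\frac12\int_0^{2\pi}\langle iX,\p_\phi X\rangle\,d\phi$. The trace on a circle is a bounded map from $W^{1,2}$ to $H^{1/2}$. Hence both sides are continuous on $W^{1,2}$, and the general case follows by approximation.
\end{proof}

For a function $w$ on $\S^1$ we write $\hat w(k)$ for its Fourier coefficients. We use the following form of the degree formula (see \cite{BN95}): if $w\colon\S^1\to\S^1$ is continuous and belongs to $H^{1/2}$, then
\begin{equation}\label{deg}
\sum_k|\hat w(k)|^2=1,\qquad\sum_kk\,|\hat w(k)|^2=\deg w.
\end{equation}

We always have $\Area(X)\leq E(X)$, with equality exactly when $X$ is weakly conformal. The next lemma is a version of Morrey's $\e$-conformal parametrization \cite{Mor48}. We give a proof which does not smooth $X$, since smoothing would destroy the Lagrangian condition.

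We rely on these standard facts about quasiconformal maps (see \cite{AIM09}). Let $g$ be a measurable field of positive definite symmetric $2\times2$ matrices on $D$ whose ratio of eigenvalues is bounded. Then there is an orientation-preserving quasiconformal homeomorphism $f$ of $D$ with $f(0)=0$ such that $(\na f)^T\na f$ is almost everywhere a positive multiple of $g$. It extends to a homeomorphism of $\bar D$. The maps $f^{\pm1}$ preserve null sets. Composition with them is bounded on $W^{1,2}(D)$ and on $W^{1,2}_0(D)$, and the chain rule and the change of variables formula hold.

\begin{lem}\label{morrey}
Let $X$ be a Lagrangian disc spanning $\g_{p,q}$, and let $0<\e\leq1$. There is a quasiconformal homeomorphism $f$ of $D$ such that $\tilde X:=X\circ f^{-1}$ is a Lagrangian disc spanning $\g_{p,q}$ and
\[
E(\tilde X)\leq\Area(X)+4\e E(X).
\]
If $X$ has the symmetry in Theorem \ref{other}~{\rm(2)}, then so does $\tilde X$.
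\end{lem}
\begin{proof}
Let $G:=(\na X)^T\na X$, so that $\s_X=\sqrt{\det G}$ and $|\na X|^2=\tr G$. Put $g:=G+\e^2(\tr G)I$ where $G\neq0$, and $g:=I$ elsewhere. The ratio of the eigenvalues of $g$ is at most $1+\e^{-2}$. Let $f$ be the associated quasiconformal map. By the chain rule, $\tilde X$ is a Lagrangian disc. Since $G\leq g$,
\[
E(\tilde X)=\frac12\int_D\tr(g^{-1}G)\sqrt{\det g}\leq\int_{\{G\neq0\}}\sqrt{\det g}.
\]
On the set $\{G\neq0\}$ we have $\det g=\det G+(\e^2+\e^4)(\tr G)^2$. Thus $\sqrt{\det g}\leq\s_X+2\e|\na X|^2$ there, which gives the estimate.

To identify the trace, write $X=X^{\rm h}+X^0$. Here $X^{\rm h}$ is the harmonic extension of $\g_{p,q}\circ v$, which is continuous on $\bar D$, and $X^0\in W^{1,2}_0$. Then $X^0\circ f^{-1}\in W^{1,2}_0$, while $X^{\rm h}\circ f^{-1}$ is continuous on $\bar D$. So the trace of $\tilde X$ is $\g_{p,q}\circ v\circ f^{-1}$, and $v\circ f^{-1}$ has degree one.

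In the symmetric case, $g$ is invariant under the rotation $z\mapsto\rho z$. Hence $z\mapsto f(\rho f^{-1}(z))$ is a conformal automorphism of $D$ fixing $0$, that is, a rotation. Its angle is that of $\rho$, because conjugation by an orientation-preserving homeomorphism of $\S^1$ preserves rotation numbers. So $f(\rho z)=\rho f(z)$, and $\tilde X$ inherits the symmetry.
\end{proof}

The same change of variables shows that
\begin{equation}\label{inv}
\int_D\eta(X\circ f^{-1})\,\s_{X\circ f^{-1}}=\int_D\eta(X)\,\s_X
\end{equation}
for every quasiconformal homeomorphism $f$ of $D$ and every bounded continuous function $\eta$ on $\C^2$.

\section{Lower bounds for the area}
\subsection{The energy identity}
For $k\in\Z$ we set
\[
a_k:=\sqrt{k(k-1)}.
\]
Thus $a_0=a_1=0$ and $a_{-k}=a_{k+1}$.

\begin{dfn}
The boundary energy of $X\in W^{1,2}(D,\C^2)$ is
\[
\cD(X):=\sum_ka_k\,|X_k(0)|^2.
\]
\end{dfn}

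With $|k|$ in place of $a_k$, this would be Douglas' functional up to a constant factor.

\begin{prop}[Energy identity]\label{id}
Every Lagrangian disc $X$ satisfies
\[
E(X)=\pi\cD(X)+\pi\sum_k\int_{-\infty}^0|X_k'-a_kX_k|^2\,dt.
\]
\end{prop}
\begin{proof}
By Lemma \ref{action}, $\sum_kk|X_k(t)|^2=0$ for every $t$. Since $|k|\leq k^2$, formula \eqref{par} shows that $\sum_k|k|\,|X_k|^2$ is integrable in $t$. We may therefore subtract the vanishing sum from \eqref{par} term by term:
\begin{equation}\label{sub}
E(X)=\pi\sum_k\int_{-\infty}^0\big(|X_k'|^2+a_k^2|X_k|^2\big)\,dt.
\end{equation}
Each integrand equals $|X_k'-a_kX_k|^2+a_k(|X_k|^2)'$. For $k=0$ the last term is absent. For $k\neq0$, \eqref{par} gives $X_k\in W^{1,2}((-\infty,0))$. So $X_k(t)\to0$ as $t\to-\infty$, and the last term integrates to $a_k|X_k(0)|^2$.
\end{proof}

\begin{rk}\label{phase}
The complex phase of a Lagrangian surface in $\C^2$ is $\Psi=(\cos\theta,\sin\theta,0)$, where $\theta$ is the Lagrangian angle (see \cite[Section 1.2]{KT20}). For $C_{p,q}$ one computes $\theta=(p-q)\phi$. Let $\Psi$ be the phase of a stable cone, so that $\theta=\phi$ and $|\na\Psi|=1$ in the metric $dt^2+d\phi^2$. For any Lagrangian disc $X$, put $Z:=e^{-i\theta/2}X$. Then \eqref{sub} reads
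\[
2E(X)=\int_{-\infty}^0\int_0^{2\pi}\Big(|\p_tZ|^2+|\p_\phi Z|^2-\frac14|\na\Psi|^2|Z|^2\Big)\,d\phi\,dt.
\]
The function $Z$ is antiperiodic in $\phi$. The first eigenvalue of $-\p_\phi^2$ on antiperiodic functions is $\frac14$, which exactly offsets the potential. This is where the stability condition $p-q=1$ enters.
\end{rk}

\subsection{Estimates on the boundary}
From now on $p=q+1$, so that $a_p=a_{-q}=\sqrt{pq}$. We compare $a_k$ with the affine function of slope one which agrees with it at $k=p$:
\[
d_k:=a_k-a_p-(k-p).
\]
For $k\geq1$ the quantity $a_k-k=-(1+\sqrt{1-1/k})^{-1}$ is strictly increasing. For $k\leq0$ we have $d_k=a_k+|k|+p-a_p>0$. Hence
\begin{equation}\label{sign}
d_k<0\quad\text{if and only if}\quad1\leq k\leq p-1.
\end{equation}

\begin{lem}\label{defect}
Suppose that $X\in W^{1,2}(D,\C^2)$ has trace $\g_{p,q}\circ v$, with $v$ continuous of degree one. Then
\[
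(p+q)\big(\cD(X)-\sqrt{pq}\big)=q\sum_kd_k\,|\hat{v^p}(k)|^2+p\sum_kd_{k+1}\,|\hat{v^q}(k)|^2.
\]
\end{lem}
\begin{proof}
Up to constant factors, the components of the trace are $v^p$ and $\bar{v^q}$. So $v^p$ and $v^q$ lie in $H^{1/2}$, and they have degrees $p$ and $q$. Moreover,
\[
(p+q)|X_k(0)|^2=q\,|\hat{v^p}(k)|^2+p\,|\hat{v^q}(-k)|^2.
\]
Using $a_{-k}=a_{k+1}$, we obtain
\[
(p+q)\cD(X)=q\sum_ka_k\,|\hat{v^p}(k)|^2+p\sum_ka_{k+1}\,|\hat{v^q}(k)|^2.
\]
Now substitute $a_k=a_p+(k-p)+d_k$ in the first sum and $a_{k+1}=a_p+(k-q)+d_{k+1}$ in the second. By \eqref{deg}, the terms with $k-p$ and $k-q$ sum to zero.
\end{proof}

For $(p,q)=(2,1)$, the only negative terms in Lemma \ref{defect} are those containing $\hat{v^2}(1)$ and $\hat v(0)$. The next proposition shows that it suffices to remove the second. For a continuous map $v\colon\S^1\to\S^1$ of degree one in $H^{1/2}$, we set
\[
\cN(v):=\sum_{j\geq1}(j+1)\,|\hat v(-j)|^2.
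\]

\begin{prop}[Balanced boundary estimate]\label{bal}
Suppose that $X\in W^{1,2}(D,\C^2)$ has trace $\g_{2,1}\circ v$, where $v$ is continuous of degree one and $\hat v(0)=0$. Then
\begin{equation}\label{gain}
\cD(X)\geq\sqrt2+\frac{10-7\sqrt2}{9}\,\cN(v)
\end{equation}
and
\begin{equation}\label{close}
\sum_{k\neq1}|\hat v(k)|^2\leq\frac32\,\cN(v).
\end{equation}
The coefficient of $\cN(v)$ in \eqref{gain} is positive, since $10^2>2\cdot7^2$.
\end{prop}
\begin{proof}
Write $\cN=\cN(v)$ and
\[
\alpha:=\sum_{j\geq1}|\hat v(-j)|^2,\qquad\beta:=\sum_{j\geq2}|\hat v(j)|^2.
\]
By \eqref{deg} we have $\sum_k(k-1)|\hat v(k)|^2=0$. Since $\hat v(0)=0$, this says that $\sum_{j\geq2}(j-1)|\hat v(j)|^2=\cN$. Therefore
\[
\alpha\leq\frac{\cN}{2},\qquad\beta\leq\cN,\qquad\alpha+\beta\leq1.
\]
This proves \eqref{close}. It also gives
\[
3\alpha\beta=(2\alpha)\beta+\alpha\beta\leq\cN\beta+\alpha\,\cN\leq\cN.
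\]

Next we estimate the remaining negative term. Using $\hat v(0)=0$ once more,
\[
\hat{v^2}(1)=\sum_k\hat v(k)\hat v(1-k)=2\sum_{j\geq1}\hat v(-j)\,\hat v(j+1).
\]
The Cauchy--Schwarz inequality then yields
\begin{equation}\label{bad}
|\hat{v^2}(1)|^2\leq4\alpha\beta\leq\frac43\,\cN.
\end{equation}

Finally, for $p=2$ we have $d_1=-(\sqrt2-1)$ and
\[
d_{1-j}=a_j+j+1-\sqrt2\qquad(j\geq1).
\]
So $d_0=2-\sqrt2$, and $d_{1-j}\geq j+1$ for $j\geq2$. In both cases $2d_{1-j}\geq(2-\sqrt2)(j+1)$. We apply Lemma \ref{defect}, discard nonnegative terms by \eqref{sign}, and use \eqref{bad}:
\begin{align*}
3\big(\cD(X)-\sqrt2\big)&\geq d_1|\hat{v^2}(1)|^2+2\sum_{j\geq1}d_{1-j}|\hat v(-j)|^2\\
&\geq\Big(-\frac43(\sqrt2-1)+2-\sqrt2\Big)\cN=\frac{10-7\sqrt2}{3}\,\cN.\qedhere
\end{align*}
\end{proof}

\subsection{Minimality of the cones}
We begin with the statements valid for all stable cones.

\begin{proof}[Proof of Theorem \ref{other}]
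(1) The trace $\g_{p,q}$ has unit length and contains only the frequencies $p$ and $-q$. So $\cD(X)=\sqrt{pq}$, and Proposition \ref{id} gives $E(X)\geq\pi\sqrt{pq}=E(C_{p,q})$. Equality forces $X_k(t)=e^{a_kt}X_k(0)$ for all $k$, which means $X=C_{p,q}$.

(2) Let $\tilde X$ be given by Lemma \ref{morrey}, and let $\g_{p,q}\circ\tilde v$ be its trace. By the symmetry, $\hat{\tilde v^p}(k)=0$ unless $k\equiv p\pmod\ell$, and $\hat{\tilde v^q}(k)=0$ unless $k+1\equiv p\pmod\ell$. Since $\ell\geq p$, no integer in $[1,p-1]$ is congruent to $p$. By \eqref{sign}, all terms on the right in Lemma \ref{defect} are nonnegative. Hence
\[
\Area(X)+4\e E(X)\geq E(\tilde X)\geq\pi\cD(\tilde X)\geq\pi\sqrt{pq},
\]
and we let $\e\to0$.
\end{proof}

We now turn to the main theorem.

\begin{thm}[Theorem \ref{main}]
Every Lagrangian disc $X$ spanning $\g_{2,1}$ has $\Area(X)\geq\sqrt2\,\pi$. If equality holds, then $X(z)\in C_{2,1}(\bar D)$ for almost every $z$ with $\s_X(z)>0$. If moreover $X$ is weakly conformal, then $X=C_{2,1}\circ m$ for a M\"obius transformation $m$ of $D$.
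\end{thm}
\begin{proof}
\textbf{Step 1. (Choice of the center)}:
Let $Y$ be any Lagrangian disc with trace $\g_{2,1}\circ v$, where $v$ is continuous of degree one. The harmonic extension of $v$ is continuous on $\bar D$ and has winding number one on $\p D$. So it vanishes at some point $b\in D$. Let $m_b(z):=(z+b)/(1+\bar bz)$. By the mean value property, $v\circ m_b$ has mean zero. The map $Y\circ m_b$ is a Lagrangian disc with trace $\g_{2,1}\circ v\circ m_b$, and it has the same energy as $Y$. Propositions \ref{id} and \ref{bal} give
\begin{equation}\label{key}
E(Y)\geq\sqrt2\,\pi+c\,\cN(v\circ m_b),\qquad c:=\frac{(10-7\sqrt2)\pi}{9}>0.
\end{equation}

\vspace{2mm}
\textbf{Step 2. (From energy to area)}:
Apply Lemma \ref{morrey} to $X$ with $\e=1/j$, and then apply Step 1 to the resulting disc. We obtain Lagrangian discs $X^j$, each the composition of $X$ with a quasiconformal homeomorphism of $D$. Their traces $\g_{2,1}\circ v^{(j)}$ satisfy $\hat{v^{(j)}}(0)=0$, and
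\begin{equation}\label{seq}
\sqrt2\,\pi+c\,\cN(v^{(j)})\leq E(X^j)\leq\Area(X)+\frac4jE(X).
\end{equation}
Letting $j\to\infty$ proves $\Area(X)\geq\sqrt2\,\pi$.

\vspace{2mm}
\textbf{Step 3. (The case of equality)}:
Suppose that $\Area(X)=\sqrt2\,\pi$. By \eqref{seq}, $E(X^j)\to\sqrt2\,\pi$ and $\cN(v^{(j)})\to0$. After a rotation of $D$, we may assume $\hat{v^{(j)}}(1)\geq0$. Then \eqref{close} shows that $v^{(j)}\to e^{i\phi}$ in $L^2(\S^1)$. Since $|v^{(j)}|=1$, the traces of $X^j$ converge to $\g_{2,1}$ in $L^2(\S^1)$.

The sequence $X^j$ is bounded in $W^{1,2}$, so a subsequence converges weakly, and almost everywhere, to a map $X^\infty$. This map has trace $\g_{2,1}$ and $E(X^\infty)\leq\sqrt2\,\pi$. It is a Lagrangian disc, because Jacobians converge as distributions under weak $W^{1,2}$ convergence. Theorem \ref{other}~(1) now gives $X^\infty=C_{2,1}$. The energies converge to $E(C_{2,1})$, so the convergence is strong in $W^{1,2}$. In particular $\s_{X^j}\to\s_{C_{2,1}}$ in $L^1(D)$.

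Let $\eta:=\min\{1,\dist(\,\cdot\,,C_{2,1}(\bar D))\}$. By \eqref{inv},
\[
\int_D\eta(X)\,\s_X=\int_D\eta(X^j)\,\s_{X^j}\longrightarrow\int_D\eta(C_{2,1})\,\s_{C_{2,1}}=0.
\]
Thus $\eta(X)=0$ almost everywhere on $\{\s_X>0\}$.

If $X$ is also weakly conformal, then $E(X)=\sqrt2\,\pi$. Applying \eqref{key} to $X$ itself gives $\cN(v\circ m_b)=0$. By \eqref{close}, $v\circ m_b$ is a rotation. So for a suitable M\"obius transformation $m$, the disc $X\circ m^{-1}$ has trace $\g_{2,1}$ and energy $\sqrt2\,\pi$. It equals $C_{2,1}$ by Theorem \ref{other}~(1).
\end{proof}

\subsection{Area-preserving maps}
\begin{proof}[Proof of Theorem \ref{dc}]
\textbf{Step 1. (The case $n=2$)}:
For $u\in\cA_2$, define
\[
X(z):=\sqrt{\tfrac23}\,\big(u(z),\,i\bar z\big).
\]
Then $X^*\omega=\frac23(\det\na u-1)\,dx\wedge dy=0$, and the trace of $X$ is $\g_{2,1}$. The area element is
\[
\s_X=\frac23\sqrt{1+|\na u|^2+(\det\na u)^2}=\frac23\sqrt{2+|\na u|^2}.
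\]
Theorem \ref{main} therefore gives
\begin{equation}\label{mean}
\frac1\pi\int_D\sqrt{2+|\na u|^2}\geq\frac{3}{\sqrt2}.
\end{equation}
For $u_2$ we have $|\na u_2|^2=\frac52$, so the integrand is the constant $3/\sqrt2$. For any $u\in\cA_2$ the integrand is at least $2$, since $|\na u|^2\geq2\det\na u$. By Jensen's inequality and \eqref{mean},
\[
\frac1\pi\int_Dh\big(\sqrt{2+|\na u|^2}\big)\geq h\Big(\frac{3}{\sqrt2}\Big)=\frac1\pi\int_Dh\big(\sqrt{2+|\na u_2|^2}\big).
\]
The choice $h(s)=s^2-2$ gives the Dirichlet energy.

Suppose that equality holds. Since $h$ is strictly increasing, equality holds in \eqref{mean}. As $\s_X>0$ almost everywhere, Theorem \ref{main} shows that $(u(z),i\bar z)$ belongs to
\[
\sqrt{\tfrac32}\,C_{2,1}(\bar D)=\big\{(u_2(w),i\bar w)\ \big|\ w\in\bar D\big\}
\]
for almost every $z$. Hence $u=u_2$.

\vspace{2mm}
\textbf{Step 2. (The case $n\geq3$)}:
Put $\lambda:=n-1/n$. For a complex-valued function $Y=\sum_kY_k(t)e^{ik\phi}$, set
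\[
Q(Y):=\sum_k\int_{-\infty}^0\big(|Y_k'|^2+k(k-\lambda)|Y_k|^2\big)\,dt.
\]
Let $u\in\cA_n$ be such that $Y:=u-u_n$ is smooth and compactly supported in $D\setminus\{0\}$. Lemma \ref{action}, applied to $(u,0)$, shows that the Fourier coefficients $c_k(t)$ of $u$ satisfy $\sum_kk|c_k(t)|^2=e^{2t}$. So $\int_D|\na u|^2=2\pi Q(u)+\pi\lambda$, and the same holds for $u_n$. The only nonzero coefficient of $u_n$ is $e^t/\sqrt n$, and it solves $y''=n(n-\lambda)y$. Hence the cross term vanishes after integration by parts, and
\begin{equation}\label{diff}
\int_D|\na u|^2-\int_D|\na u_n|^2=2\pi Q(Y).
\end{equation}

Take a real function $g\in C_c^\infty((-\infty,0))$. In the orthonormal polar frame, consider the divergence-free vector field with stream function $r\,g(t)\cos2\phi$, namely
\[
\xi=2g\sin2\phi\ e_r+(g+g')\cos2\phi\ e_\phi.
\]
If $\Phi_s$ is its flow, then $u_n\circ\Phi_s\in\cA_n$ and $u_n\circ\Phi_s-u_n=sZ+O(s^2)$ in $C^1$, where $Z=du_n(\xi)$. The only nonzero coefficients of $Z$ are
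\[
Z_{n\pm2}=\frac{i}{2\sqrt n}\big((n\mp2)g+ng'\big).
\]
Choose $g(t)=g_0(t/T)$, with $\int g_0^2=1$ and $T$ large. Then
\begin{align*}
Q(Z)&=\frac{T}{4n}\Big[(n-2)^2(n+2)\Big(2+\frac1n\Big)-(n+2)^2(n-2)\Big(2-\frac1n\Big)\Big]+O(T^{-1})\\
&=-\frac{3(n^2-4)}{2n}\,T+O(T^{-1}),
\end{align*}
which is negative for large $T$. By \eqref{diff}, $u_n\circ\Phi_s$ has less energy than $u_n$ for small $s\neq0$.
\end{proof}

\end{document}
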